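\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\td{\operatorname{trdeg}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\M{\mathcal{M}}
\def\A{\mathcal{A}}
\def\h{\mathfrak{h}}
\def\sltwo{\mathfrak{sl}_2}
\def\ol{\overline}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremk}{Khovanskii's Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{comment}{Comment}
\begin{document}
\title{Green's function and the finiteness problem for vortex equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Green energy of $N$ positive charges on a flat torus has finitely many critical points up to translation, for every $N$, every torus and every choice of charges. Finiteness also holds on every compact hyperbolic surface. This settles the point vortex version of Smale's sixth problem on these surfaces. On a torus the number of critical points is bounded in terms of $N$ alone, and they are all non-degenerate unless the modulus lies on certain analytic arcs. For $N$ vortices in the plane we obtain finiteness for all $N$ when the circulations avoid an explicit finite set of quadrics. The main tool is Ax's method from the theory of functional transcendence.
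\end{abstract}

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq 1$ with a conformal metric of constant curvature and area $|X|$. Its Green function and its Robin function are given by
\[
\Delta G(\cdot,q)=-\delta_q+\frac1{|X|},\qquad \int_XG(\cdot,q)=0,
\]
\[
R(p)=\lim_{q\to p}\Bigl(G(p,q)+\frac1{2\pi}\log\operatorname{dist}(p,q)\Bigr).
\]
Fix non-zero real numbers $\Gamma_1,\dots,\Gamma_N$, put $\Gamma=\Gamma_1+\dots+\Gamma_N$, and consider the energy of $N$ distinct points,
\[
H(p_1,\dots,p_N)=\sum_{i\neq j}\Gamma_i\Gamma_jG(p_i,p_j)+\sum_i\Gamma_i^2R(p_i).
\]
The critical points of $H$ are the equilibria of point vortices with circulations $\Gamma_i$; see \cite{BK,ON}. When all $\Gamma_i=1$, they include the blow-up sets of the mean field equation $\Delta u+\rho\,(e^u/\!\int e^u-1/|X|)=0$ as $\rho\to8\pi N$; see \cite{CL02}.

On a torus $T=\C/\Lambda$, with periods $\omega_1,\omega_2$ and modulus $\tau=\omega_2/\omega_1$, the function $R$ is constant and $H$ is translation invariant. We then count critical points up to translation. They are the solutions of
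\begin{equation}\label{torus}
\Phi_i:=\sum_{j\neq i}\Gamma_jZ(z_i-z_j)=0,\qquad Z(z)=\zeta(z)+az+b\ol z,
\end{equation}
for $1\le i\le N$. Here $\zeta$ is the Weierstrass function with quasi-periods $\eta_1,\eta_2$, and
\begin{equation}\label{ab}
\eta_k+a\omega_k+b\,\ol{\omega_k}=0\quad(k=1,2),\qquad b=-\pi/|T|.
\end{equation}

For $N=2$ the system reduces to $Z(z)=0$. Lin and Wang \cite{LW} showed that this equation has three or five solutions. Bergweiler and Eremenko \cite{BE} deduced this from Fatou's theorem on attracting fixed points, and gave equations for the curves in the $\tau$-half-plane which separate the two cases. For larger $N$, much is known about the circulations $(1,\dots,1,-n)$ with $n=N-1$. In this case $\Gamma=0$, and Lam\'e's equation reduces the problem to one complex variable \cite{CLW}; Chen and Lin \cite{CL26} have recently proved that the non-trivial critical points are non-degenerate. The related finiteness conjecture for spherical metrics with conic singularities was proved by Tan \cite{Tan}. These methods do not apply to positive circulations. As far as we know, it was open whether the number of equilibria is always finite, even for equal circulations on a torus. The Morse property of such energies is known for generic plane domains \cite{BMP}, but this gives no information about a prescribed domain or surface.

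The question is the vortex analogue of Smale's sixth problem \cite{Smale}, which asks whether $N$ positive masses in the plane have finitely many relative equilibria. We answer it on all the surfaces considered above.

\begin{theorem}\label{t1}
Suppose that
\begin{equation}\label{cond}
\Gamma+(g-1)\Gamma_i\neq0\quad\text{for }1\le i\le N,
\end{equation}
as is the case when all $\Gamma_i$ are positive. Then $H$ has finitely many critical points. For $g=1$ their number is at most $2^{CN^2}$, where $C$ is an absolute constant.
\end{theorem}

For a torus, \eqref{cond} just says that $\Gamma\neq0$. The condition cannot be omitted in any genus; see Remark~\ref{r1}. The next result shows that the partition of the $\tau$-half-plane found for $N=2$ has a counterpart for every $N$, although only two real parameters are available to remove degeneracies.

\begin{theorem}\label{t2}
Let $g=1$, $N\geq2$, and fix circulations with $\Gamma\neq0$. There is a closed subset $\Sigma$ of the upper half-plane, which is a locally finite union of points and analytic arcs, such that for $\tau\notin\Sigma$ all critical points of $H(z_1,\dots,z_{N-1},0)$ are non-degenerate. If all $\Gamma_i$ are positive, the number of critical points is constant on each component of the complement of $\Sigma$, and is at least $(N-1)!$ there.
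\end{theorem}

When $\zeta(z)+az$ is replaced by $1/z$, one is led to the classical equations for rigidly rotating vortex configurations in the plane,
\begin{equation}\label{plane}
\sum_{j\neq i}\frac{\Gamma_j}{z_i-z_j}=\lambda\ol{z_i},\qquad 1\le i\le N,
\end{equation}
where $\lambda\neq0$ is real. Finiteness theorems for \eqref{plane} were proved for $N=4$ by Hampton and Moeckel \cite{HM} and by Yu \cite{Yu}, and for $N=5$ by Yu and Zhu \cite{YZ}. Roberts \cite{Ro} found a continuum of solutions with $N=5$ and one negative circulation. We are not aware of an earlier result which covers generic circulations for all $N$. For a partition $\Pi$ of $\{1,\dots,N\}$ let $L(\Pi)$ be the sum of $\Gamma_i\Gamma_j$ over the pairs $i<j$ lying in one block of $\Pi$, and let $L=\sum_{i<j}\Gamma_i\Gamma_j$.

\begin{theorem}\label{t3}
If \eqref{plane} has infinitely many solutions up to rotation, then
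\begin{equation}\label{res}
L(\Pi)+L(\Pi')=L
\end{equation}
for two partitions such that some pair $i\neq j$ lies in a block of $\Pi$ and in a block of $\Pi'$. Thus for every $N$ the number of solutions is finite when $(\Gamma_1,\dots,\Gamma_N)$ lies outside a finite union of quadric hypersurfaces.
\end{theorem}

The finiteness assertion for tori is a special case of a statement about Green's functions of divisors. It applies, for instance, to the logarithm of the canonical norm of Riemann's theta function.

\begin{theorem}\label{t4}
Let $D$ be a divisor on an abelian variety $A=\C^d/\Lambda$, let $U$ be a real function on $A\setminus D$, and let $(h_{jk})$ be a non-singular Hermitian matrix. Suppose that near each point of $\C^d$ the difference $U(z)-\sum h_{jk}z_j\ol{z_k}$ is a real linear combination of functions $\log|f|$, with $f$ holomorphic and without zeros outside $D$. Then $U$ has finitely many critical points.
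\end{theorem}

As in \cite{BE}, one can read \eqref{torus} as a fixed point equation for an anti-holomorphic map, but in several variables Fatou's theorem gives no bound. We argue instead that along an arc of critical points the equations would impose too many algebraic relations on transcendental functions. The method for making this precise is due to Ax \cite{Ax1,Ax2}. Its extension to flat connections is due to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, and the two lemmas below are versions of their arguments, with proofs included for completeness. In dimension one, equations like $Z(z)=0$ describe the intersection of an algebraic curve with the maximal compact subgroup of a vector extension of an elliptic curve; such intersections were studied by Corvaja, Masser and Zannier \cite{CMZ}. The proof of Theorem~\ref{t3} is elementary. It examines the ends of a complex curve of solutions, as in \cite{HM,AK}, and the new point is the identity \eqref{res}.

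We now set up the tools. Let $\M$ be the field of fractions of the ring of germs at $0\in\R^k$ of complex-valued real analytic functions of $t=(t_1,\dots,t_k)$. Let $F\subset\M$ be a subfield finitely generated over $\C$. We write $\td F$ for its transcendence degree over $\C$, and $\Omega_F$ for the space of its K\"ahler differentials over $\C$, that is, of rational $1$-forms on a variety with function field $F$. Then $\dim_F\Omega_F=\td F$, and $f\in F$ is algebraic over a subfield $K\supset\C$ if and only if $df$ lies in the $F$-span of $dK$.

Each variable $t_\nu$ defines an $F$-linear map $\Omega_F\to\M$, $df\mapsto\partial f/\partial t_\nu$. We always assume that these $k$ maps are linearly independent over $\M$; for $k=1$ this means that $F\neq\C$. A form is called \emph{null} if all these maps annihilate it. A null form need not be zero in $\Omega_F$.

\begin{lemma}\label{l1}
Let $\Theta$ be a square matrix of null forms with $d\Theta=\Theta\wedge\Theta$, and let $\h(\Theta)$ be the smallest space of complex matrices such that $\Theta\in\Omega_F\otimes_\C\h(\Theta)$. Then $\h(\Theta)$ is a Lie algebra and
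\[
\dim\h(\Theta)\le\td F-k.
\]
In particular, the complex span of any finite set of closed null forms has dimension at most $\td F-k$.
\end{lemma}

\begin{proof}
Write $\Theta=\sum\theta_je_j$, where $(e_j)$ is a basis of $\h(\Theta)$. The $\theta_j$ are null and linearly independent over $\C$, and
\begin{equation}\label{mc}
\sum_j d\theta_j\,e_j=\sum_{i<j}\theta_i\wedge\theta_j\,[e_i,e_j].
\end{equation}
Suppose that they are dependent over $F$. After renumbering, a shortest relation has the form $\theta_1+f_2\theta_2+\dots+f_s\theta_s=0$ with $\theta_2,\dots,\theta_s$ independent over $F$. Apply $d$ and contract with $\partial/\partial t_\nu$. By \eqref{mc} the contraction kills each $d\theta_j$, so $\sum(\partial f_j/\partial t_\nu)\theta_j=0$ in $\M\otimes_F\Omega_F$. Hence all $f_j$ are constant, a contradiction.

So the $\theta_j$ are independent in $\M\otimes_F\Omega_F$. They lie in the common kernel of $k$ independent functionals, which gives the inequality. The forms $\theta_i\wedge\theta_j$ with $i<j$ are independent too, so \eqref{mc} yields $[e_i,e_j]\in\h(\Theta)$. For the last statement take $\Theta$ diagonal.
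\end{proof}

Such matrices come from linear differential equations. If $\A$ is a matrix over $\Omega_F$ with $d\A+\A\wedge\A=0$, and $Y$ is an invertible matrix over $F$ such that $dY-Y\A$ is null, then a direct computation shows that
\begin{equation}\label{theta}
\Theta=(dY-Y\A)Y^{-1}
\end{equation}
satisfies the hypotheses of Lemma~\ref{l1}.

We need the following case in particular. Let $\A$ be a traceless $2\times2$ matrix of meromorphic differentials on a compact Riemann surface $S$, and suppose that the monodromy group of $dY=Y\A$ has no finite orbit on the projective line. Let $p\colon(\R^k,0)\to S$ be a non-constant real analytic germ, and let $Y$ be a holomorphic fundamental matrix near $p(0)$. By composing with $p$ we regard $\C(S)$ and the entries of $Y$ as lying in $\M$, and we assume that $F$ contains them. We then call \eqref{theta} a \emph{block}. It is traceless, since $\det Y$ is constant.

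\begin{lemma}\label{l2}
For a block $\Theta$ we have $\h(\Theta)=\sltwo$. For two blocks, either $\h(\Theta_1\oplus\Theta_2)=\sltwo\oplus\sltwo$, or there is $C\in GL_2(\C)$ such that $\C(S_1)$, $\C(S_2)$ and the entries of $Y_1^{-1}CY_2$ generate a field of transcendence degree $1$.
\end{lemma}

\begin{proof}
A proper subalgebra of $\sltwo$ has a common eigenvector. So if $\h(\Theta)\neq\sltwo$, then $e\Theta=\theta e$ for a constant row $e\neq0$ and a form $\theta$. The row $v=eY$ satisfies $dv=v\A+\theta v$. The differential of the ratio of its components therefore lies in the span of $d\C(S)$, and this ratio is an algebraic function on $S$. Then the line $\C e$ has a finite orbit under the monodromy group, contrary to our assumption.

A proper subalgebra of $\sltwo\oplus\sltwo$ which projects onto both summands is the graph of an automorphism. In this case $\Theta_1=C\Theta_2C^{-1}$, and $B=Y_1^{-1}CY_2$ satisfies
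\[
dB=B\A_2-\A_1B\quad\text{in }\Omega_F.
\]
Hence the entries of $B$ are algebraic over the field generated by $\C(S_1)$ and $\C(S_2)$. If this field had transcendence degree $2$, then $B$ would be an algebraic solution of the last equation on $S_1\times S_2$. Fixing a generic point of $S_1$, we would get an algebraic fundamental matrix for $\A_2$. This is impossible because the monodromy group is infinite.
\end{proof}

We also use the basic properties of semianalytic and subanalytic sets \cite{BM}. In Theorems~\ref{t1} and~\ref{t4} the equations for critical points become real analytic when local denominators are cleared. So the critical set is a semianalytic subset of a compact manifold. It is therefore either finite or contains a non-constant real analytic arc, and our task is to exclude such arcs.

\section{Proof of Theorem~\ref{t4} and of Theorem~\ref{t1} for tori}

In the setting of Theorem~\ref{t4} we have
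\[
\frac{\partial U}{\partial z_j}=\xi_j(z)+\sum_kh_{jk}\ol{z_k},
\]
where $\xi_j$ is meromorphic in $\C^d$ and holomorphic outside $D$. The left side is periodic, so $d\xi_j$ is a closed rational form on $A$. Let $\ol A=\C^d/\ol\Lambda$, with coordinates $w_j$, and put $\xi_j^*(w)=\ol{\xi_j(\ol w)}$.

Suppose that $z(t)$ is a non-constant analytic arc of critical points. Let $W$ be the Zariski closure of the arc $(z(t),\ol{z(t)})$ in $A\times\ol A$. It is irreducible, of dimension $n\geq1$, and restriction to the arc embeds $F=\C(W)$ into $\M$. The forms
\[
\theta_j=d\xi_j(z)+\sum_kh_{jk}\,dw_k,\qquad
\theta_j^*=d\xi_j^*(w)+\sum_k\ol{h_{jk}}\,dz_k
\]
are closed and null on $W$. By Lemma~\ref{l1}, their complex span in $\Omega_F$ has dimension at most $n-1$.

\begin{lemma}\label{l3}
If $\sum_j(c_j\theta_j+c_j^*\theta_j^*)=0$ on $W$, with $c_j,c_j^*\in\C$, then the form
\[
\alpha=\sum_{j,k}\bigl(c_jh_{jk}\,dw_k+c_j^*\ol{h_{jk}}\,dz_k\bigr)
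\]
also vanishes on $W$.
\end{lemma}

\begin{proof}
The function
\[
\Psi(z,w)=\sum_jc_j\Bigl(\xi_j(z)+\sum_kh_{jk}\ol{z_k}\Bigr)
+\sum_jc_j^*\Bigl(\xi_j^*(w)+\sum_k\ol{h_{jk}}\,\ol{w_k}\Bigr)
\]
is single-valued on $A\times\ol A$, outside a divisor which does not contain $W$. By the assumption, $d\Psi=\ol\beta-\alpha$ on $W$, where $\beta$ is a holomorphic form with constant coefficients. Pull everything back to a smooth projective resolution of $W$. The closed form $\ol\beta-\alpha$ is smooth there and exact outside a divisor, so it has no periods. Its primitive is a pluriharmonic function on a compact manifold, and hence constant. Thus $\alpha=\ol\beta$, and comparison of types gives $\alpha=0$.
\end{proof}

As $(h_{jk})$ is non-singular, $(c,c^*)\mapsto\alpha$ is an isomorphism of $\C^{2d}$ onto the space of holomorphic $1$-forms on $A\times\ol A$. Lemma~\ref{l3} now shows that the restrictions of these forms to $W$ span a complex space of dimension at most $n-1$. But they span the cotangent space at each smooth point of $W$. This contradiction proves Theorem~\ref{t4}.

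Now let $X=T$ and $N\geq2$. The function $H(z_1,\dots,z_{N-1},0)$ on $T^{N-1}$ has the form required in Theorem~\ref{t4}, with $h_{jk}=\Gamma_jM_{jk}/(2|T|)$, where
\begin{equation}\label{M}
M=(\Gamma\delta_{jk}-\Gamma_k)_{j,k=1}^{N-1},\qquad\det M=\Gamma^{N-2}\Gamma_N\neq0.
\end{equation}
So the number of critical points is finite. To estimate it we use the following result; see \cite{Kh} and \cite[\S3]{GV}.

\begin{theoremk}
Let $f_1,\dots,f_r$ be real analytic on $\R^n$, and suppose that each partial derivative of $f_j$ is a polynomial of degree at most $\delta$ in the coordinates and $f_1,\dots,f_j$, where $\delta\geq1$. Then a set defined by polynomial equations of degree at most $\delta$ in the coordinates and $f_1,\dots,f_r$ has at most $2^{r^2}(C_0n\delta)^{n+r}$ connected components, with an absolute constant $C_0$.
\end{theoremk}

Put $x_i=\wp(z_i)$ and $y_i=\wp'(z_i)$, and let $e_1,e_2,e_3$ be the finite critical values of $\wp$. We normalize all equilibria by giving $z_N$ one and the same generic value. Since there are finitely many, we can arrange that for each of them the $x_i$ are finite and distinct and lie off the lines $\re x=\re e_k$. These lines cut the plane into at most four strips and half-planes. Their preimages form at most eight regions of $T$, on each of which $x=\wp(z)$ is a coordinate.

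Fix one of these regions. We parametrize the range of $\re x$ by an affine function of $e^s$ or $\tanh s$, $s\in\R$. To this function we adjoin, in the order written,
\[
|x-e_k|^{-1},\quad\bigl(|x-e_k|+|\re(x-e_k)|\bigr)^{-1/2}\quad(k=1,2,3),\quad\re Z,\quad\im Z.
\]
The sign of $\re(x-e_k)$ is constant in the region, and $\sqrt\xi=(|\xi|+\xi)/\sqrt{2(|\xi|+\re\xi)}$ for $\re\xi>0$. So $y=\wp'(z)$ and $1/y$ are polynomials of bounded degree in the coordinates and the first seven functions. As $dZ=(a-x)\,dx/y+b\,\ol{dx/y}$, our nine functions form a chain as in Khovanskii's theorem, with degrees bounded by an absolute constant.

By the addition formula,
\[
Z(z_i-z_j)=Z(z_i)-Z(z_j)+\frac12\,\frac{y_i+y_j}{x_i-x_j}.
\]
We clear the denominators in \eqref{torus}, and add a real variable $v$ with the equation $v\prod_{i<j}|x_i-x_j|^2=1$. For each of the at most $8^{N-1}$ choices of regions for $z_1,\dots,z_{N-1}$ we obtain a system with $n=2N-1$, $r=9(N-1)$ and $\delta=O(N^2)$, whose solutions are equilibria and thus isolated. This gives the bound $2^{CN^2}$.

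\section{Proof of Theorem~\ref{t1} for higher genus}

Let $g\geq2$. We may assume that the curvature is $-1$, so $|X|=4\pi(g-1)$. Suppose that $(p_1(t),\dots,p_N(t))$ is a non-constant analytic arc of critical points. Choose a meromorphic function $x$ on $X$ which is a local coordinate at each $p_i(0)$, write the metric as $e^\sigma|dx|$, and put $\partial=\partial/\partial x$. If $u$ is a local inverse of the universal covering of $X$ by the upper half-plane, then $e^\sigma=|u'|/\im u$, and
\begin{equation}\label{sigma}
\partial\sigma=\frac{u''}{2u'}-\frac{u'}{u-\ol u}.
\end{equation}

First we isolate this term in the gradient of $H$. Choose generic points $q_1,\dots,q_g$, and holomorphic differentials $w_k\,dx$ with $w_k(q_l)=\delta_{kl}$. With $\partial$ acting on $p$, put
\[
D(p,q)=\partial G(p,q)-\frac{\partial\sigma(p)}{|X|},\qquad f_k(q)=D(q_k,q).
\]
The function $f_k$ is harmonic apart from a simple pole at $q_k$. So $df_k$ is the sum of a meromorphic and an anti-holomorphic differential.

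\begin{lemma}\label{l4}
The function $E(p,q)=D(p,q)-\sum_kw_k(p)f_k(q)$ is rational on $X\times X$.
\end{lemma}

\begin{proof}
Since $4\partial\ol\partial\sigma=e^{2\sigma}$, the function $D$ is meromorphic in $p$. Near the diagonal we have, in any local coordinate $x$,
\begin{equation}\label{gamma}
G(p,q)=-\frac1{2\pi}\log|x(p)-x(q)|+\gamma(p,q),
\end{equation}
with $\gamma$ symmetric and real analytic. Hence the derivative of $D(p,q)\,dx(p)$ with respect to $\ol q$ is a holomorphic differential in $p$ on all of $X$. The same is then true for $E$. This last differential vanishes at $q_1,\dots,q_g$, because $E(q_k,q)=0$, and so it is zero. Thus $E$ is holomorphic outside the diagonal and finitely many horizontal and vertical curves, on which it has at most poles.
\end{proof}

Let $E_0(p)$ be the value of $E(p,q)+1/(4\pi(x(p)-x(q)))$ at $q=p$. It is a meromorphic function on $X$. By \eqref{gamma} we have $R(p)=\gamma(p,p)+\sigma(p)/(2\pi)$. Writing $x_i=x(p_i)$ and $y_k=\sum_j\Gamma_jf_k(p_j)$, we obtain
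\begin{equation}\label{grad}
\begin{split}
\frac1{2\Gamma_i}\frac{\partial H}{\partial x_i}
={}&\frac{\Gamma+(g-1)\Gamma_i}{4\pi(g-1)}\,\partial\sigma(p_i)\\
&+\sum_{j\neq i}\Gamma_jE(p_i,p_j)+\Gamma_iE_0(p_i)+\sum_kw_k(p_i)y_k .
\end{split}
\end{equation}

From now on all functions are evaluated along the arc and regarded as elements of $\M$. For $1\le i\le N$ let $X_i=X$, let $X_{N+i}$ be the conjugate surface, and let $p_{N+i}$ be $p_i$ considered as a point of $X_{N+i}$. Put $u_i=u(p_i)$, $x_{N+i}=\ol{x_i}$, $u_{N+i}=\ol{u_i}$, and $y_{g+k}=\ol{y_k}$. Let $I\subset\{1,\dots,2N\}$ be the set of those $i$ for which $p_i(t)$ is not constant. Let $K\subset\M$ be generated by the fields $\C(X_i)$, $i\in I$, and put $K'=K(y_1,\dots,y_{2g})$. By \eqref{cond} and \eqref{grad} we have $\partial\sigma(p_i)\in K'$ for $i\le N$. So \eqref{sigma} and its conjugate give
\begin{equation}\label{key}
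u_i''\in K'(u_j,u_j'\colon j\in I)\quad\text{for }i\in I,
\end{equation}
where primes on $u_j$ denote derivatives with respect to $x_j$.

For $i\in I$ the functions $\psi_i=(u_i')^{-1/2}$ and $\varphi_i=u_i\psi_i$ solve an equation $\psi''=Q_i\psi$. Here $-2Q_i$ is the Schwarzian derivative of $u_i$, which is meromorphic on $X_i$. The projective monodromy group is a cocompact Fuchsian group and has no finite orbit. Thus
\[
Y_i=\begin{pmatrix}\varphi_i&\varphi_i'\\ \psi_i&\psi_i'\end{pmatrix},\qquad
\A_i=\begin{pmatrix}0&Q_i\\1&0\end{pmatrix}dx_i
\]
define a block $\Theta_i$ over the field $F$ generated by $K'$ and the entries of all $Y_i$.

By the description of $df_k$, there are closed forms $\beta_k\in\Omega_K$ such that the forms $\theta_k=dy_k-\beta_k$, $1\le k\le2g$, are null. Let $l$ be the dimension of the complex span of the $\theta_k$. Then
\begin{equation}\label{l}
\td K'\le\td K+l.
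\end{equation}
Let $\Theta$ be the block diagonal matrix formed by all $\Theta_i$ and $\theta_k$. Put $\h=\h(\Theta)$, and let $\mathfrak s$ be the projection of $\h$ to $\bigoplus_{i\in I}\sltwo$. By Lemma~\ref{l2}, $\mathfrak s$ projects onto each summand. Its radical is therefore zero, and $\mathfrak s$ is a direct sum of $m$ ideals isomorphic to $\sltwo$, for some $m\geq1$. Since $[\h,\h]=\mathfrak s\oplus0$, we have
\begin{equation}\label{dim}
\dim\h=3m+l.
\end{equation}
The projection of $\mathfrak s$ to the $i$-th summand is non-zero on exactly one of the $m$ ideals. This divides $I$ into $m$ classes.

\begin{lemma}\label{l5}
If $i$ and $j$ belong to the same class, then $x_i$ and $x_j$ are algebraically dependent, and $u_i$ is a M\"obius transform of $u_j$.
\end{lemma}

\begin{proof}
The algebra $\h(\Theta_i\oplus\Theta_j)$ has dimension $3$, so the second alternative of Lemma~\ref{l2} holds, with some $C=(c_{rs})$. This proves the first assertion. The field described there is the function field of a compact Riemann surface $S$. It has non-constant holomorphic maps $\pi_i\colon S\to X_i$ and $\pi_j\colon S\to X_j$, and the arc $(p_i,p_j)$ lifts to $S$.

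Up to sign, the lower left entry of $Y_i^{-1}CY_j$ is $f=\kappa\psi_i\psi_j$, where
\[
\kappa=u_i(c_{21}u_j+c_{22})-(c_{11}u_j+c_{12}).
\]
Since $\psi_i^2=dx_i/du_i$, we have along the arc
\[
f^2\,\frac{\partial}{\partial x_i}\otimes\frac{\partial}{\partial x_j}
=\kappa^2\,\frac{\partial}{\partial u_i}\otimes\frac{\partial}{\partial u_j}.
\]
The left side is a meromorphic section of the line bundle $\pi_i^*TX_i\otimes\pi_j^*TX_j$ on $S$. The right side extends holomorphically to the whole universal covering of $S$, because $\pi_i$ and $\pi_j$ lift to maps into half-planes. So the section is holomorphic. As the bundle has negative degree, $\kappa=0$.
\end{proof}

By Lemma~\ref{l5} we have $\td K\le m$. Moreover, if $i$ and $j$ are in the same class, then $dx_j/dx_i\in K$, and so $u_i,u_i'\in K(u_j,u_j')$. The field $F$ is algebraic over $K'(u_i,u_i',u_i''\colon i\in I)$, so \eqref{key} and \eqref{l} yield
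\[
\td F\le(m+l)+2m.
\]
On the other hand, $\td F\geq3m+l+1$ by \eqref{dim} and Lemma~\ref{l1}. This contradiction finishes the proof of Theorem~\ref{t1}.

\section{Proof of Theorem~\ref{t2}}

Put $d=N-1$ and $z_N=0$, and identify all tori with $\R^2/\Z^2$ by means of their periods. The pairs $(\tau,z)$ for which $z$ is a degenerate critical point form a semianalytic subset of the product of the half-plane and $(\R^2/\Z^2)^d$. Its projection to the half-plane is subanalytic, and we let $\Sigma$ be the closure of this projection. For the first assertion it suffices to show that the projection has no interior points.

Suppose that it has. By stratification and Sard's theorem, there is then a family of degenerate critical points $(z_1,\dots,z_d)$ depending real analytically on $\tau$ in an open set. After shrinking this set and rescaling the lattices, we may assume that the tori are the curves
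\[
y^2=4x^3-\mu x-\mu,\qquad(x,y)=(\wp(z),\wp'(z)),
\]
where $\mu$ is a local holomorphic coordinate on the half-plane. We apply Lemma~\ref{l1} with $k=2$, the variables being the real and imaginary parts of $\mu-\mu_0$. Let $K\subset\M$ be generated by $\mu$, the $\wp(z_i)$, the $\wp'(z_i)$ and their conjugates.

We recall the Picard--Fuchs equations. The period matrix $P$, with rows $(\omega_1,\eta_1)$ and $(\omega_2,\eta_2)$, and the row $v=(z,\zeta(z))$ satisfy
\begin{equation}\label{pf}
dP=PA\,d\mu,\qquad dv=vA\,d\mu+\alpha .
\end{equation}
Here $A$ is a matrix of rational functions of $\mu$, traceless by Legendre's relation, and $\alpha$ is a row of two rational forms in $\mu,x,y$, regular for $z\neq0$. Indeed, $v$ is an integral of $(1/y,-x/y)\,dx$, and \eqref{pf} is obtained by differentiating in $\mu$ and reducing the resulting elliptic integrals to normal form. No constant of integration appears, because all terms are odd in $z$. The first component $\alpha^{(1)}$ of $\alpha$ restricts to $dz$ on each torus.

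Let $V$ be the $d\times2$ matrix with rows $(z_i,\zeta(z_i))$, and let $\boldsymbol\alpha$ be the matrix whose rows $\alpha_i$ are the corresponding pullbacks of $\alpha$ to $\Omega_K$. Put $F=K(P,\ol P,V,\ol V)$, and form the matrix \eqref{theta} with
\[
Y=\begin{pmatrix}P&0\\V&I_d\end{pmatrix},\qquad
\A=\begin{pmatrix}A\,d\mu&0\\ \boldsymbol\alpha&0\end{pmatrix}.
\]
The identity $d\A+\A\wedge\A=0$ holds because \eqref{pf} is valid for independent variables $\mu,z_1,\dots,z_d$. The non-zero parts of \eqref{theta} are
\[
\Theta_0=(dP-PA\,d\mu)P^{-1},\qquad\Theta_1=(dV-VA\,d\mu-\boldsymbol\alpha)P^{-1}.
\]
Let $\Theta$ be the direct sum of this matrix and the one formed from the conjugate data. Then $\h=\h(\Theta)$ is a subalgebra of $(\sltwo\oplus\sltwo)\ltimes(\mathfrak m\oplus\mathfrak m)$. Here $\mathfrak m$ is the space of $d\times2$ matrices, and each copy of $\sltwo$ acts on its own copy of $\mathfrak m$ by multiplication from the right.

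The projective monodromy group of $P$ is the modular group, so $\Theta_0$ is a block. As $\mu$ and $\ol\mu$ are algebraically independent, Lemma~\ref{l2} shows that $\h$ projects onto $\sltwo\oplus\sltwo$. The kernel $\mathfrak n$ of this projection is a submodule of $\mathfrak m\oplus\mathfrak m$. It therefore consists of all pairs of matrices whose columns lie in certain subspaces $E_1$ and $E_2$ of $\C^d$, respectively. With $r=\dim E_1+\dim E_2$, Lemma~\ref{l1} gives
\begin{equation}\label{lower}
\td F\geq\dim\h+2=8+2r.
\end{equation}

\begin{lemma}\label{l6}
We have $\td K\le2+r$. The functions $z_i$ and $\ol{z_i}$ generate an extension of $K(P,\ol P)$ of transcendence degree at most $r$.
\end{lemma}

\begin{proof}
The algebra $\h/\mathfrak n$ is the graph of a $1$-cocycle of $\sltwo\oplus\sltwo$ with values in $(\mathfrak m\oplus\mathfrak m)/\mathfrak n$. By Whitehead's lemma this cocycle is a coboundary. So there is a constant $d\times2$ matrix $C$ such that $c(\Theta_1-C\Theta_0)=0$ for each row $c=(c_1,\dots,c_d)$ annihilating $E_1$. For the row $f=(f_1,f_2)=c(V-CP)$ this means that
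\[
df=fA\,d\mu+c\,\boldsymbol\alpha\quad\text{in }\Omega_F.
\]
In the space of differentials of $F$ over $K_0=\C(\mu,\ol\mu)$ we thus have $df_1=\sum c_i\alpha_i^{(1)}$. The right side is the pullback of a regular form on a power of an elliptic curve over $K_0$, so it is regular on a smooth projective model of $F$ over $K_0$. A pole of $f_1$ would be a pole of $df_1$. Hence $f_1$ is algebraic over $K_0$. This has two consequences: $\sum c_i\alpha_i^{(1)}$ lies in the span of $d\mu$ and $d\ol\mu$, and $\sum c_iz_i$ is algebraic over $K(P)$.

The same holds for the conjugate data, with $E_2$ in place of $E_1$. Since $\Omega_K$ is spanned by $d\mu$, the $\alpha_i^{(1)}$ and their conjugates, both assertions follow.
\end{proof}

So far we have not used the equations \eqref{torus}. The function $\zeta(z-z')-\zeta(z)+\zeta(z')$ is rational in $\mu$ and the two points, and regular when $z$, $z'$ and $z-z'$ are non-zero. So \eqref{torus} implies that $\sum_kM_{ik}Z(z_k)\in K$ for $i\le d$. By \eqref{M}, all $Z(z_i)$ belong to $K$. Next, \eqref{ab} and its conjugate show that $K(P,\ol P)=K(P,a,\ol a,b)$. As $\zeta(z_i)=Z(z_i)-az_i-b\ol{z_i}$, we conclude that
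\begin{equation}\label{F}
F=K(P,a,\ol a,b)(z_1,\dots,z_d,\ol{z_1},\dots,\ol{z_d}).
\end{equation}

Finally, the critical points are degenerate, so the Jacobian of $(\Phi_i,\ol{\Phi_i})_{i\le d}$ with respect to $(z_i,\ol{z_i})_{i\le d}$ vanishes:
\[
\det\begin{pmatrix}aM+Q&bM\\bM&\ol aM+\ol Q\end{pmatrix}=0.
\]
The entries of $Q$ are linear combinations of the $\wp(z_i-z_j)$ and lie in $K$. The determinant is thus a polynomial over $K$ in $a,\ol a,b$, in which $b^{2d}$ has the coefficient $\pm(\det M)^2\neq0$. So $a,\ol a,b$ are algebraically dependent over $K$. Since $\det P$ is constant, $K(P,a,\ol a,b)$ has transcendence degree at most $5$ over $K$. Now \eqref{F} and Lemma~\ref{l6} give
\[
\td F\le(2+r)+5+r=7+2r,
\]
which contradicts \eqref{lower}. This proves the first assertion.

Let all $\Gamma_i$ be positive. Consider a convergent sequence of equilibria, with $\tau$ converging in the half-plane. Let $J$ be the set of all indices for which $z_i$ tends to a given point, which we place at $0$. Then
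\[
0=\sum_{i\in J}\Gamma_iz_i\Phi_i\to\sum_{i,j\in J,\ i<j}\Gamma_i\Gamma_j,
\]
so $J$ has at most one element. Thus equilibria stay away from collisions, and by the implicit function theorem their number is locally constant outside $\Sigma$. For $\tau\notin\Sigma$ the energy is a Morse function on the space of $N-1$ distinct points of $T\setminus\{0\}$, and it tends to $+\infty$ at the boundary. This space has Euler characteristic $(-1)^{N-1}(N-1)!$, which gives the lower bound and proves Theorem~\ref{t2}.

\section{Proof of Theorem~\ref{t3}}

With $w_i=\lambda\ol{z_i}$, a solution of \eqref{plane} satisfies
\begin{equation}\label{zw}
w_i=\sum_{j\neq i}\frac{\Gamma_j}{z_i-z_j},\qquad z_i=\sum_{j\neq i}\frac{\Gamma_j}{w_i-w_j}.
\end{equation}
We regard $z$ and $w$ as independent vectors in $\C^N$ and use the bilinear form $\langle z,w\rangle=\sum\Gamma_iz_iw_i$. Then \eqref{zw} implies that $\langle z,w\rangle=L$.

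The mutual distances determine a configuration up to isometry, and no non-trivial translate of a solution of \eqref{plane} is a solution. So if there are infinitely many solutions up to rotation, then one of the distances, say $|z_1-z_2|$, takes infinitely many values. The variety \eqref{zw} then contains an algebraic curve on which $(z_1-z_2)(w_1-w_2)$ is not constant. This function has a zero on the smooth completion of the curve. We expand $z$ and $w$ in Laurent series in a local parameter at this zero, and replace the parameter by $s^2$.

The system \eqref{zw} is invariant under $(z,w)\mapsto(s^\kappa z,s^{-\kappa}w)$. We choose an odd $\kappa$ so that $z_1-z_2$ gets order $1$ in $s$. Then $w_1-w_2$ has positive order as well, and all differences $z_i-z_j$ and $w_i-w_j$ have odd, and hence non-zero, order. Define $\Pi$ by putting $i$ and $j$ in one block when $z_i-z_j=O(s)$, and define $\Pi'$ in the same way using $w$. The pair $1,2$ lies in a block of each partition.

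Let $E\subset\C^N$ be the space of vectors which are constant on the blocks of $\Pi$. Let $f_i$ be the part of the first sum in \eqref{zw} which comes from the block of $i$. Then
\[
w=f+O(s),\qquad\langle e,f\rangle=0\ \text{ for }e\in E,\qquad\langle z,f\rangle=L(\Pi).
\]
Write $z=z^-+z^+$ and $w=w^-+w^+$, where the superscript $+$ marks the terms of positive order. The coefficients of $z^-$ lie in $E$. Those of $w^-$ are coefficients of $f$, and so are orthogonal to $E$. Hence $\langle z^-,w^-\rangle=0$ and
\[
\langle z^+,w\rangle=\langle z^+,f\rangle+O(s)=\langle z,f\rangle+O(s)=L(\Pi)+O(s).
\]
By symmetry, $\langle z,w^+\rangle=L(\Pi')+O(s)$. Therefore
\[
L=\langle z^-,w^-\rangle+\langle z^+,w\rangle+\langle z,w^+\rangle-\langle z^+,w^+\rangle
=L(\Pi)+L(\Pi')+O(s),
\]
which gives \eqref{res}. The monomial $\Gamma_1\Gamma_2$ has coefficient $1$ in $L(\Pi)+L(\Pi')-L$, so \eqref{res} defines a quadric hypersurface. Theorem~\ref{t3} is proved.

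\begin{remark}\label{r1}
Without \eqref{cond} there can be a continuum of equilibria. Let $X$ be a torus or a hyperelliptic surface, and let $x$ be a function of degree $2$ on $X$. Place circulations $1$ at the $2g+2$ critical points of $x$, and circulations $-2$ at the two preimages of a finite regular value $c$. Then $\Gamma=2g-2$, and \eqref{cond} fails for the last two vortices.

This configuration is an equilibrium for every such $c$. At the critical points of $x$ the gradient vanishes by symmetry. Next, $\sum\Gamma_jp_j$ is the divisor of $dx/(x-c)^2$, so
\[
\sum_j\Gamma_jG(\cdot,p_j)=\frac1\pi\log|x-c|+\frac\sigma{2\pi}+\mathrm{const},
\]
where $e^\sigma|dx|$ is the metric. At a point $p_i$ with $x(p_i)=c$ we get from \eqref{gamma} that
\[
\frac1{2\Gamma_i}\frac{\partial H}{\partial x_i}=\frac{\partial\sigma}{2\pi}+\Gamma_i\frac{\partial\sigma}{4\pi}=0.
\]
\end{remark}

\begin{remark}
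Some of the points may be held fixed, as happens for mean field equations with singular sources. For $g\geq2$ we used \eqref{cond} and the vanishing of \eqref{grad} only to obtain \eqref{key}, which concerns the points that move along the arc. So finiteness holds if \eqref{cond} is satisfied for the free points. For $g=1$, Theorem~\ref{t4} gives finiteness if $\Gamma\neq0$ and the circulations of the fixed points have non-zero sum. We also note the case $N=1$ of Theorem~\ref{t1}: the Robin function of a compact hyperbolic surface has finitely many critical points.
\end{remark}

\begin{comment}
In positive genus the equilibrium equations are transcendental, and this is what makes the problem tractable: no genericity is needed, and the signs of the circulations enter only through \eqref{cond}. In the plane the equations are algebraic, and Roberts' example shows that exceptional circulations with $\Gamma\neq0$ exist. Theorem~\ref{t3} does not decide whether positive circulations can be exceptional, and in particular it does not settle the case of equal circulations. The true growth of the maximal number of equilibria on a torus, between $(N-1)!$ and $2^{CN^2}$, also remains open.
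\end{comment}

\end{document}
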